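\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\M{{\overline{\mathcal M}}}
\def\H{{\overline{\mathcal H}}}
\def\T{\mathcal T}
\def\O{\mathcal O}
\def\J{\mathsf J}
\def\1{\mathbf 1}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\t{{\mathbf t}}
\def\gL{\Lambda}
\def\lan{\langle}
\def\ran{\rangle}
\def\llan{\langle\!\langle}
\def\rran{\rangle\!\rangle}
\def\ch{\operatorname{ch}}
\def\tr{\operatorname{tr}}
\def\ev{\operatorname{ev}}
\def\ft{\operatorname{ft}}
\def\eu{\operatorname{eu}}
\def\rk{\operatorname{rk}}
\def\Nm{\operatorname{Nm}}
\def\Ind{\operatorname{Ind}}

\title[Semisimple quantum K-theory and adelic $R$-matrices]
{Semisimple quantum K-theory in all genera \\ and adelic $R$-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the K-theoretic counterpart of the Givental--Teleman theorem. Every semisimple field theory with values in the K-theory of the stacks $\M_{g,n}/S_n$ is shown to be a sum over graphs, governed by an {\em adelic $R$-matrix}: a matrix power series at each root of unity. For a projective manifold with semisimple quantum cohomology, we express this matrix through genus-$0$ data. The result is a closed formula for its permutation-equivariant K-theoretic Gromov--Witten classes of all genera.
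\end{abstract}

\maketitle

\section*{Introduction}

By a {\em sector} we mean a connected component of the moduli stack of pairs $(C,h)$, where $C$ is a stable curve with at least one marked point, and $h$ is an automorphism which may permute the marked points. With complex coefficients, a class $E$ in the topological K-theory of the stack $\M_{g,n}/S_n$ is the same as the collection of even cohomology classes $\ch\tr_hE$ on the sectors \cite{AR}. A cohomological field theory lives on the sector $h=1$. Quantum K-theory lives on all of them, and our aim is to compute it on all of them in the semisimple case.

Let $\gL\supset\CC$ be an algebraically closed field with Adams operations, i.e. $\CC$-linear endomorphisms $\Psi^r$ such that $\Psi^1=1$ and $\Psi^r\Psi^s=\Psi^{rs}$. They extend to $H^{2k}(\,\cdot\,;\gL)$ with the factor $r^k$, and to series in $z$ by $z\mapsto rz$. For a $\gL$-space $V$, put $V_r=\gL\otimes_{\Psi^r}V$. Then $\Psi^r$ maps $V_s$ to $V_{rs}$, and acts likewise on tensors and linear maps.

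A {\em K-field theory} of rank $N$ consists of an $N$-dimensional space $V$, a non-degenerate symmetric tensor $\eta\in V\otimes V$, a vector $\sigma\in V_2$, and even cohomology classes $\Omega(C,h)$ on the bases of families of pairs $(C,h)$, compatible with base change. The class depends linearly on an input $x_o\in V_r$ for each $h$-orbit $o$ of $r$ marked points. It is extended to disconnected curves multiplicatively, an orbit of $r$ copies of a connected curve $C_0$ contributing $\Psi^r\Omega(C_0,h^r)$. There is one axiom.

\smallskip

\noindent{\em Gluing.} Let $e$ be an orbit of $r$ nodes, and $\tilde C$ the normalization at $e$. The preimage of $e$ consists either of two orbits of length $r$, or of one orbit of length $2r$, in which case we call $e$ {\em flipped}. Put $\eta[e]=\Psi^r\eta$ and $\eta[e]=\Psi^r\sigma$ respectively. Then $\Omega(C,h)$ is the contraction of $\Omega(\tilde C,h)$ with $\eta[e]$.

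\smallskip

The theory is {\em semisimple} if the algebra defined on $V$ by $\eta$ and the $3$-pointed sphere with $h=1$ is isomorphic to $\gL^N$. A vector $\1\in V$ is a {\em flat unit} if marking one more orbit, with the input $\Psi^r\1$, gives the pull-back of $\Omega$.

An {\em adelic function} $f(q)$ is a collection of power series $f_\zeta(z)$, one for each root of unity $\zeta$, regarded as expansions at $q=\zeta e^z$. No relation between them is assumed. Let $o$ be an orbit of $r$ smooth points, and $\zeta$ the eigenvalue of $h^r$ on the cotangent line $L$ at one of them. We put
\[ f[o]:=\Psi^r\big(f_\zeta(c_1(L))\big). \]
When $f$ is a Laurent polynomial, this is $\ch\tr_h\bigotimes_{p\in o}f(L_p)$.

\medskip

{\tt Theorem 1} (classification). {\em Let $R$ and $v$ be adelic functions with values in the isomorphisms $V\to\gL^N$ and in $\gL^N$, such that
\begin{equation}\label{sympl}
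\big(R_\zeta(z)\otimes R_{1/\zeta}(-z)\big)\eta=\sum_i e_i\otimes e_i,\qquad v^i_1(0)\neq0\ \text{ for all } i.
\end{equation}
Then the sum over stable graphs
\[ \Omega^{R,v}=\sum_\Gamma\iota_{\Gamma*}\Big[\prod_{\rm vertices}\bigoplus_i\Nm(v^i)\ \prod_{\rm legs}R(L)\ \prod_{\rm edges}\frac{(R(L_+)\otimes R(L_-))\eta-\sum e_i\otimes e_i}{1-L_+L_-}\Big] \]
is a semisimple K-field theory, and every semisimple K-field theory has this form. If the theory has a flat unit, then $v=R\1$.}

\medskip

Here $e_i$ is the standard basis of $\gL^N$. The vertex class $\Nm$ and the sum are spelled out in (\ref{norm}) and (\ref{graph}). The pair $(R,v)$ is unique up to renumbering its rows and multiplying them by signs and by characters of $\QQ/\ZZ$.

Let now $X$ be a projective manifold without odd cohomology. (This is automatic when quantum cohomology is semisimple \cite{HMT}.) Take for $\gL$ the field of series $\sum c_iQ^{\lambda_i}$ with real $\lambda_i\to+\infty$, where $\Psi^rQ=Q^r$. Let $\gL_+$ consist of the series with all $\lambda_i>0$. Curves of degree $d$ get the weight $Q^d:=Q^{\int_d\omega}$, for a K\"ahler class $\omega$. Put $V=K^0(X)\otimes\gL$ and $H=H^*(X;\gL)$, and fix $\tau\in K^0(X)\otimes\gL_+$. The {\em K-theoretic Gromov--Witten classes} are
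\[ \Omega^X(x_1,\dots,x_n)=\sum_{d,l}Q^d\,p_*\Big(\O^{vir}\prod_{j\le n}\ev_j^*x_j\prod_{j>n}\ev_j^*\tau\Big)^{S_l}, \]
where $p:\M_{g,n+l}(X,d)\to\M_{g,n}$. As in \cite{G9}, an $r$-cycle of the last $l$ points carries the input $\Psi^r\tau$.

Our formula for these classes has three ingredients. The first consists of the derivatives of the genus-$0$ J-functions in K-theory and in cohomology:
\[ \J(q)x=x+\sum_\alpha\llan x,\frac{\phi_\alpha}{1-qL}\rran_\tau\,\phi^\alpha,\qquad
\J^H_\theta(z)y=y+\sum_\alpha\llan y,\frac{\varphi_\alpha}{-z-\psi}\rran_\theta\,\varphi^\alpha. \]
The bases are Poincar\'e-dual. The double brackets sum over all degrees and any number of further inputs, $\tau$ (permutable) or $\theta\in H$. The second ingredient is the cohomological $R$-matrix $R^H_\theta(z):H\to\gL^N$ at a semisimple point $\theta$. It is the inverse of the matrix $\Psi R$ of \cite{GQ}, and is determined by the genus-$0$ Frobenius structure and its Euler field. The third is a characteristic class. For $\zeta$ of order $m$, put
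\begin{equation}\label{Delta}
\log\Delta_\zeta(z)=\sum_x\sum_{k=1}^m\sum_{i\geq0}\frac{B_i(1-k/m)}{i!}\,(mz)^{i-1}\,s_{\zeta^k}^{(i-1)}(x).
\end{equation}
Here $x$ runs over the Chern roots of $T_X$, $B_i$ are the Bernoulli polynomials, $s^{(-1)}(x)=\int_0^xs$, and, with principal logarithms,
\[ s_\xi(x)=-\log(1-\xi e^{-x})\ \ (\xi\neq1),\qquad s_1(x)=\log\frac{mx}{1-e^{-x}}. \]

\medskip

{\tt Theorem 2} (reconstruction). {\em There is a unique $\theta\in H$ for which $\J^H_\theta(z)^{-1}\Delta_1(z)^{-1}\ch\J(e^z)$ is an invertible power series. If the quantum cohomology of $X$ is semisimple at $\theta$, then $\Omega^X=\Omega^{R,R\1}$, where
\begin{equation}\label{R}
R_\zeta(z)=\Big[\Psi^m\big(R^H_\theta\,(\J^H_\theta)^{-1}\big)\Big](mz)\ \Delta_\zeta(z)^{-1}\ \ch\J(\zeta e^z).
\end{equation}
If the big quantum cohomology of $X$ is generically semisimple, this applies to generic $\omega$ and $\tau$.}

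\medskip

{\tt Remarks.} (1) On the sector $h=1$, Theorem 1 is Teleman's classification \cite{Te}, which established Givental's formula \cite{GQ}. Our proof follows Teleman's plan, with cyclic covers in place of curves. Field theories on spaces of covers go back to \cite{JKK}. The topological input is a theorem of Putman \cite{Pu}, which we have to extend to pointed ramified covers.

(2) The regularity of (\ref{R}) at $z=0$ is a form of the genus-$0$ adelic characterization of \cite{GT,G3}. In higher genus, Givental \cite{G9} expressed the K-theoretic potential through twisted cohomological potentials of all the orbifolds $X\times B\ZZ_M$. Together with \cite{Te}, this already implies that the numerical invariants of a semisimple target are in principle determined by genus $0$. What is new here is the classification, which uses no target space, and a closed formula for the classes themselves. Chou, Herr and Lee \cite{CHL} reduce genus $g$ to genus $0$ of a symmetric power of $X$, and Tang \cite{Ta} reconstructs genus $1$.

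(3) All statements disregard torsion. The classes $\Omega^X$ without marked points are also determined, by the unit property: pull-back from a sector to its universal quotient curve is injective.

\section*{Sectors as spaces of cyclic covers}

Call an orbit of $r$ nodes {\em balanced} if $h^r$ acts trivially on the product $L_+\otimes L_-$ of the cotangent lines to the branches. For a non-flipped orbit, this means that the two preimage orbits have inverse eigenvalues. For a flipped one, it means that the preimage orbit has eigenvalue $1$. Unbalanced nodes persist throughout a sector. Balanced orbits label the branches of its boundary, which has normal crossings. By gluing, a theory is determined by the sectors without unbalanced nodes.

Write $\ZZ_M=\frac1M\ZZ/\ZZ$, with the generator $h=1/M$. By a {\em cover} we mean an admissible $\ZZ_M$-cover $C\to C'$, possibly disconnected, of a connected stable curve $C'$ of genus $g$ with $n$ distinguished points. These include all smooth branch points. Each of them is declared {\em marked} or {\em unmarked}. Unmarked ones must be branch points, and at least one point is marked. From now on $g$, $n$, $\psi_j$ and $\kappa_k=\pi_*c_1(\omega_{\log})^{k+1}$ refer to $C'$ with all its distinguished points. In particular $\kappa_0=2g-2+n$.

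Over a point with monodromy $a$ of order $m$ lies an orbit of length $M/m$. Its eigenvalue $\zeta(a)$ has order $m$, and $c_1(L)=\psi/m$. The map $a\mapsto\zeta(a)$ does not depend on $M$. It is a bijection from $\QQ/\ZZ$ onto the roots of unity, and $\zeta(-a)=1/\zeta(a)$. The point is {\em totally ramified} if $m=M$. On covers induced from the subgroup $\ZZ_{M/r}$, the class $\Omega$ is by definition $\Psi^r$ of the class for that subgroup.

Mark on $C$ only the preimages of the marked points. An unstable component is then a sphere with an involution, whose fixed points are unmarked and which interchanges two special points. We call it a {\em bridge}. Contracting a bridge gives a balanced flipped node, and each such node arises this way uniquely up to isomorphism. Hence the coarse space of a sector without unbalanced nodes is homeomorphic to a component of a space of covers, modulo renumbering of the points. To the cover made of $r$ bridges alone, we assign the covector dual to $\Psi^r\sigma$. With this convention, {\em at every node of $C'$ the class $\Omega$ is obtained by contraction with $\Psi^r\eta$}, where $r$ is the length of the orbit over that node.

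\section*{Adelic graph sums}

Let $v$ be a scalar adelic function with $v_1(z)=\delta\exp\sum_{k>0}b_kz^k$, $\delta\neq0$. On the spaces of covers, put
\begin{equation}\label{norm}
\Nm(v)=\Psi^M\Big(\delta^{-\kappa_0}e^{-\sum_{k>0}b_k\kappa_k}\Big)\prod_{\text{unmarked }o}v[o].
\end{equation}
For $M=1$ this is the familiar effect of moving the dilaton shift of the point target space to $-zv_1(z)$. The class $\Nm(1)=1$ is the quantum K-theory of the point at $\tau=0$.

Formula (\ref{norm}) is compatible with induction, and the $\kappa_k$ are additive at nodes. So $\Nm(v)$ satisfies the gluing axiom at balanced nodes, with $\eta=1$ and $\sigma=v_{-1}(0)^2/\Psi^2\delta$, its value on a bridge. On the remaining sectors we define it by gluing at the unbalanced nodes. This gives a theory of rank $1$. For a vector $v$, let $\Omega^v=\bigoplus_i\Nm(v^i)$ be the direct sum. It is a theory on $\gL^N$, with $\eta'=\sum e_i\otimes e_i$ and $\sigma'=\sum\sigma^ie_i$.

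Given $R$ as in (\ref{sympl}), define $\sigma\in V_2$ by
\begin{equation}\label{sigma}
\Psi^2(R_1(0))\,\sigma=\sigma'.
\end{equation}
Let $\iota$ be the projection to a sector from the stack of triples $(C,h,E)$, where $E$ is a set of orbits of nodes. It is finite and unramified. Its normal bundle has one line for each balanced $e\in E$, with the Euler class $\eu_e=-c_1(L_+\otimes L_-)$. For unbalanced $e$, put $\eu_e=1$. Let $R[e]$ be the tensor product of the $R[o]$ over the one or two orbits above $e$, and let $C_E$ be the normalization at $E$. We define
\begin{equation}\label{graph}
\Omega^{R,v}(C,h)=\iota_*\Big\lan\Omega^v(C_E,h),\ \bigotimes_oR[o]x_o\otimes\bigotimes_{e\in E}\frac{R[e]\eta[e]-\eta'[e]}{\eu_e}\Big\ran.
\end{equation}
The division takes place in power series, and is possible by (\ref{sympl}) and (\ref{sigma}). By the Lefschetz--Riemann--Roch formula for $\iota_\Gamma$, this is $\ch\tr_h$ of the sum displayed in Theorem 1.

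Let us check the axiom. Formula (\ref{graph}) remains true for disconnected curves, since $\Psi^r$ commutes with the operation $\iota_*(\,\cdot\,/\prod\eu_e)$, which preserves degrees. Now pull it back to the stack of curves with a chosen orbit of nodes $e$. The terms with $e\notin E$ meet this stack transversely, and have $\eta'[e]$ at $e$, by the axiom for $\Omega^v$. The terms with $e\in E$ acquire the excess factor $\eu_e$, and have $R[e]\eta[e]-\eta'[e]$ at $e$. The sum has $R[e]\eta[e]$ there, as required.

On smooth covers, (\ref{graph}) reduces to
\begin{equation}\label{smooth}
\Omega=\sum_{i=1}^N\Nm(v^i)\prod_{\text{marked }o}R^i[o]\,x_o,
\end{equation}
where $R^i$ are the rows of $R$. The case of the $3$-pointed sphere shows that $\Omega^{R,v}$ is semisimple. This proves the first half of Theorem 1.

\section*{Stable cohomology of cyclic covers}

We say that a statement holds {\em stably} if, for fixed $M$ and $n$, it holds in any given range of cohomological degrees once $g$ is large enough. A cover is {\em pointed} if a preimage of each distinguished point is chosen.

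\medskip

{\tt Lemma 1.} {\em (a) Each component of the space of smooth covers stably has the cohomology $\gL[\kappa_1,\kappa_2,\dots;\psi_1,\dots,\psi_n]$.

(b) If one point is totally ramified, then the space of pointed smooth covers with given monodromies is connected, and stably has the same cohomology.}

\medskip

{\em Proof.} For $\mathcal M_{g,n}$, (a) is due to Harer, Looijenga \cite{Lo} and Madsen--Weiss \cite{MW}. Putman's theorem \cite[Theorem A]{Pu} concerns a surface of genus $g\geq2k^2+7k+2$ with any number of punctures and boundary circles. It says that the mapping classes acting trivially on $H_1(\,\cdot\,;\ZZ_M)$ form a group with the same rational $H_k$ as the whole mapping class group. By transfer, so does each intermediate subgroup. The stabilizer of a cover is such a subgroup, and (a) follows. The stabilizer of a pointed ramified cover need not be one, so (b) requires an argument.

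Let $\Sigma$ be a surface with one puncture and $b\geq1$ boundary circles, and $\Gamma(\Sigma)$ its mapping class group. Let $F$ be the set of isomorphism classes of extensions to $\Sigma$ of a given $\ZZ_M$-cover of $\partial\Sigma$. We assume that the monodromy at the puncture is a generator. Then $F$ is a torsor over $H^1(\bar\Sigma,\partial\Sigma;\ZZ_M)=H_1(\bar\Sigma;\ZZ_M)$, where $\bar\Sigma$ has the puncture filled in. Pushing the puncture along a loop translates $F$ by a generator times the class of the loop. So $\Gamma(\Sigma)$ acts transitively, which gives the connectedness.

Denote by $A_k$ the stable value of $H_k(\Gamma(\Sigma);\QQ)$. It does not depend on $b$. The augmentation
\[ H_k(\Gamma(\Sigma);\QQ[F])\to A_k \]
is stably onto, by transfer. We show that it is stably bijective, by induction on $k$ and then on $b$. For $b=1$, an element of $F$ is determined by its monodromy homomorphism, and Putman's theorem applies.

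For $b>1$, use the complex of ordered non-separating systems of arcs which join two given points on different boundary circles. It is $(g-2)$-connected, and $\Gamma(\Sigma)$ is transitive on its $p$-simplices. The stabilizer is $\Gamma(\Sigma_p)$, where the cut surface $\Sigma_p$ has genus $g-p$ and $b-1+p$ boundary circles \cite{Wa}. Sort the covers by their holonomies $\beta\in\ZZ_M^{p+1}$ along the arcs. This splits $F$ into non-empty sets $F_\beta$ of the same kind for $\Sigma_p$. The augmented spectral sequence
\[ E^1_{p,j}=\bigoplus_{\beta\in\ZZ_M^{p+1}}H_j(\Gamma(\Sigma_p);\QQ[F_\beta]),\qquad p\geq-1, \]
converges stably to zero. For $j<k$ each summand is $A_j$, and the face maps omit one entry of $\beta$. Thus the row is $A_j$ tensored with the augmented bar resolution of $\ZZ_M$, and is exact. It follows that $E^1_{0,k}\to E^1_{-1,k}$ is onto. By the induction on $b$, we have $E^1_{0,k}=\bigoplus_{\beta_0}A_k$. The summand $(\beta_0,\beta_1)$ of $E^1_{1,k}$ maps onto $A_k$, so its boundary identifies the copies $\beta_0$ and $\beta_1$. Therefore $E^1_{-1,k}$ is a quotient of $A_k$, and the induction is complete.

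Finally, let $b=n-1$. The cotangent lines at the chosen points map the space of pointed covers to $(\CC P^\infty)^b$. The homotopy fiber has the rational homology just computed, and so its stable cohomology is freely generated by the $\kappa_k$ and the $\psi$-class of the puncture. The Leray--Hirsch theorem gives (b). \qed

\section*{From smooth curves to nodal ones}

Take two families of covers with marked points of opposite monodromies, and join them at these points. Over the circle bundle of $L_+\otimes L_-$ the new node can be smoothed. We call this {\em sewing}. The sewn family is homotopic to the nodal one in the space of all covers. Hence its class $\Omega$ is the contraction of the classes of the two families, modulo $\psi_++\psi_-$. Its $\kappa$-classes are the sums of theirs.

\medskip

{\tt Proposition 1.} {\em Let $\Omega$ be a K-field theory, and $R$, $v$ adelic functions with $R$ invertible and $v^i_1(0)\neq0$. Suppose that (\ref{smooth}) holds stably on smooth covers having a totally ramified marked point. Then (\ref{sympl}) and (\ref{sigma}) hold, and $\Omega=\Omega^{R,v}$.}

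\medskip

{\em Proof.} Sew two spaces of covers of large genus, each with two totally ramified marked points of monodromies $\pm a$. Apply (\ref{smooth}) to both and to the result. By Lemma 1, we obtain an identity between polynomials in the $\kappa$-classes, the outer $\psi$-classes, and $\psi_+=-\psi_-$. Cancelling the outer factors $R$ and the factors $\Nm(v^i)$, all of which are invertible, we get (\ref{sympl}). Sewing a bridge to an unramified marked point, for $M=2$, gives (\ref{sigma}) in the same way. So $\Omega^{R,v}$ is defined, and has the same $\eta$ and $\sigma$ as $\Omega$.

We now show that $D=\Omega-\Omega^{R,v}$ vanishes on each space $\H$ of covers over $\M_{g,n}$, by induction on $3g-3+n$. We work in degrees up to the real dimension of $\H$. Choose a marked point, with monodromy $a$. Let $\T$ be the space of smooth covers of very large genus $G$ with three marked points, of monodromies $-a$, $h$ and $a-h$. Sew $\H$ to $\T$ at the first of them.

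The sewn curves lie in the following open set $U$ of covers over $\M_{g+G,n+1}$. The two remaining points of $\T$ lie on one {\em special} component of $C'$, of geometric genus at least $G$. Moreover, lowering this genus by $G$ and merging the two points gives a stable graph of type $(g,n)$.

Stratify $U$ by requiring that the nodes on the special component persist and that it acquire no new ones. The rest of the curve may vary freely. In a specialization from one stratum to another, the dimension of the moduli space of the special component drops. So $U$ is built by attaching the strata one at a time, each as a closed smooth substack of an open set.

Each stratum is the image, under a finite map, of products $\mathcal H_0\times\prod_j\H_j$ of spaces of pointed covers. Its cohomology injects into theirs. Here $\mathcal H_0$ consists of smooth covers of genus at least $G$ with a totally ramified marked point, and $\dim\H_j<\dim\H$. Two things follow.

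Firstly, $D$ vanishes on the stratum, by gluing, the assumption, and the induction hypothesis. Secondly, the normal Euler class of the stratum is a non-zero multiple of $\prod(\psi_++\psi_-)$, taken over the nodes on the special component. By Lemma 1(b), each factor is monic in a polynomial generator of $H^*(\mathcal H_0)$. So multiplication by the Euler class is injective in our range of degrees.

By the Gysin sequence, a class vanishing off a closed stratum is the push-forward of some class $\beta$ on it. Its restriction to the stratum is $\beta$ times the Euler class. If this vanishes too, then $\beta=0$. Attaching the strata in turn, we find that $D=0$ on $U$.

The two theories agree on $\T$. Hence the contraction of $D|_{\H}$ with $\Omega|_{\T}$ is divisible by $\psi_++\psi_-$ in $H^*(\H)\otimes H^*(\T)$. The second factor is a polynomial ring. Send its generator $\psi_-$ to $-\psi_+$, and the other generators to $0$. By (\ref{smooth}), the constant term of $\Omega|_\T$ maps the tensor product of its two free input spaces onto the input space at the sewing point. Since $\psi_+$ is nilpotent, $D|_{\H}=0$. \qed

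\section*{Classification}

Let $\Omega$ be semisimple. We construct $R$ and $v$ satisfying the assumption of Proposition 1. Let $\epsilon_i$ be the primitive idempotents of $V$, and choose $\delta_i$ with $\delta_i^2=(\epsilon_i,\epsilon_i)$, in the pairing inverse to $\eta$.

\smallskip

{\em Degree zero.} Fix $M$. For $a\in\ZZ_M$ of order $m$, let $W_a=V_{M/m}$ be the input space at a point of monodromy $a$. It is dual to $W_{-a}$. Covers of the $3$-pointed sphere define a graded product on $W=\bigoplus W_a$, for which the pairing is invariant. A cover of a sphere is determined by its monodromies, so this product is commutative and associative. The subalgebra $W_0=V_M$ is semisimple, with the idempotents $\epsilon_{i,0}=\Psi^M\epsilon_i$.

Consider a cover of a torus with holonomies $a$ and $0$ along a basis of cycles, and with one unramified marked point carrying $\epsilon_{i,0}$. Pinching one cycle or the other, we find
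\[ \tr(\epsilon_{i,0}\,|\,W_a)=\tr(\epsilon_{i,0}\,|\,W_0)=1. \]
Thus $W_a$ is the direct sum of the $N$ lines $\epsilon_{i,0}W_a$. Each is paired non-trivially with $\epsilon_{i,0}W_{-a}$. Therefore the non-zero homogeneous elements of $\epsilon_{i,0}W$ form an abelian group, which is an extension of $\ZZ_M$ by $\gL^\times$. As $\gL$ is algebraically closed, it has exactly $M$ splittings $a\mapsto\epsilon_{i,a}$.

For $M=rM'$, the operation $\Psi^r$ embeds the group for $M'$ into the group for $M$. By counting, it maps the $M'$ splittings of the former onto the splittings of the latter over $\ZZ_{M'}$. So the splittings form an inverse system of non-empty finite sets, and we can choose them compatibly for all $M$.

Now take a smooth cover with all points marked, and degenerate it into $3$-pointed spheres. We see that the degree-$0$ part of $\Omega$ equals $\Psi^M\delta_i^{2-2g}$ on the inputs $\epsilon_{i,a_1},\dots,\epsilon_{i,a_n}$, and vanishes when different $i$ are mixed.

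\smallskip

{\em Caps.} A {\em cap} is a trivial cover of large genus $G$ with one marked point. By Lemma 1(a), its class at $\psi=0$ is dual to a polynomial $Z^G(\kappa)$ with values in $W_0$. The constant term is $\mathbf e^G$, where $\mathbf e=\Psi^M\sum\delta_i^{-2}\epsilon_i$ is invertible. Sewing two caps to a fixed sphere gives
\[ Z^{G+G'}(\kappa+\kappa')=Z^G(\kappa)Z^{G'}(\kappa'). \]
Thus $\mathbf e^{-G}Z^G$ is stably independent of $G$, and its logarithm is linear in $\kappa$. The cover is induced from $M=1$. Hence there are $b^i_k\in\gL$, independent of $M$, such that
\[ Z^G=\Psi^M\sum_i\delta_i^{-2G}e^{-\sum_kb^i_k\kappa_k}\,\epsilon_i. \]

\smallskip

{\em Tubes.} A {\em tube} is a cover of large genus $G$ with two points, of monodromies $a$ and $-a$, whose monodromy group is generated by $a$. Tubes are induced from totally ramified ones, and so form a connected space. Let both points be marked, and set the $\psi$-class of the second to $0$. The class of the tube is then an operator $E^G(\kappa,\psi)$ on $W_a$, with the constant term $\mathbf e^G$. Sewing its second point and a cap to a fixed sphere gives
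\[ E^{G+G'}(\kappa+\kappa',\psi)=Z^{G'}(\kappa')E^G(\kappa,\psi). \]
Setting $\kappa=0$, we conclude that stably
\[ E^G(\kappa,\psi)=Z^G(\kappa)\rho_a(\psi),\qquad\rho_a(0)=1, \]
for a power series $\rho_a$ independent of $G$. If $a\neq0$ and the first point is unmarked, the same argument gives $Z^G(\kappa)u_a(\psi)$ with $u_a\in W_a[[\psi]]$.

Let $\zeta=\zeta(a)$ have order $m$. Take $M=m$, and define $R$ and $v$ by
\[ \rho_a(mz)x=\sum_i\frac{R^i_\zeta(z)x}{\Psi^m\delta_i}\,\epsilon_{i,a},\quad
u_a(mz)=\sum_i\frac{v^i_\zeta(z)}{\Psi^m\delta_i}\,\epsilon_{i,a},\quad
v^i_1(z)=\delta_i\,e^{\sum b^i_kz^k}. \]
For $M=rm$, the objects $\rho_a$, $u_a$ and $\epsilon_{i,a}$ are obtained from these by applying $\Psi^r$.

\smallskip

{\em Conclusion.} Consider the smooth covers of large genus with given monodromies $a_1,\dots,a_n$, one of the points being totally ramified. They form a connected space. It contains the family sewn from a fixed sphere, $n$ tubes and two caps. The pull-back to this family is stably injective: it preserves the $\psi_j$, and sends each $\kappa_k$ to a sum of independent variables. On the family, $\Omega$ is the degree-$0$ class of the sphere evaluated on the tubes and caps. Substituting the formulas above, we get (\ref{smooth}). By Proposition 1, $\Omega=\Omega^{R,v}$.

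The only choices made were the numbering of the $\epsilon_i$, the signs of the $\delta_i$, and the splittings. Changing the last two multiplies $R^i_{\zeta(a)}$ and $v^i_{\zeta(a)}$ by $\pm\chi_i(a)$, for a character $\chi_i$ of $\QQ/\ZZ$. Applied to $\Omega^{R,v}$ with $\delta_i=v_1^i(0)$ and $\epsilon_{i,a}=\Psi^M\delta_i\cdot\Psi^r(R_\zeta(0)^{-1}e_i)$, the construction returns $(R,v)$. This is the uniqueness stated in the Introduction.

Suppose that $\1$ is a flat unit. Marking an unmarked point in (\ref{smooth}) gives $v_\zeta=R_\zeta\1$ for $\zeta\neq1$. For $M=1$, the relation $\kappa_k=\ft^*\kappa_k+\psi_{n+1}^k$ gives $\ft^*\Nm(v^i)=\Nm(v^i)\,v_1^i(\psi_{n+1})$, and hence $v_1=R_1\1$. Theorem 1 is proved.

\section*{Application to target spaces}

Let a permutation $h$ act on $X^n$, and let $E$ be an $h$-equivariant class there. By the fixed point formula, the trace of $p_*(\O^{vir}\ev^*E)$ on a sector with this permutation depends only on $\ch\tr_hE\in H^*((X^n)^h)=\bigotimes_oH$. We identify $V_r$ with $H$ by means of $\Psi^r\ch$. This makes $\Omega^X$ a multilinear function of inputs $x_o\in V_r$.

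\medskip

{\tt Lemma 2.} {\em $\Omega^X$ is a K-field theory with the flat unit $\1=\O_X$.}

\medskip

{\em Proof.} These are Lee's axioms \cite{Lee}, and we need only see that their proofs are equivariant. In the stack of prestable curves, the preimage of a boundary branch of $\M_{g,n}$ is a normal crossing divisor. Its branches $D_i$ correspond to the nodes of the rational chain contracted to the given node. Its structure sheaf has the resolution
\[ \bigoplus\O_{D_i}\to\bigoplus\O_{D_i\cap D_j}\to\cdots, \]
on which the reversal of the chain acts with the usual signs. Take the tensor product of these resolutions over an orbit of nodes, pull it back to stable maps, and cut the curves at the chosen nodes. Each node of the orbit then contributes the same $\ZZ_2$-equivariant class on $X\times X$, namely the alternating sum over chains. We take for $\eta$ the underlying class, which is inverse to the quantum metric, and for $\sigma$ its trace under the transposition. Cyclically permuted factors contribute $\Psi^r$, and the gluing axiom follows.

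The unit property comes from the isomorphism $R\pi_*\O=\O$ for contractions of rational components. It is canonical, and hence equivariant. \qed

\medskip

By Proposition 1, we now need to compute $\Omega^X$ only on smooth covers. This does not require semisimplicity. Let $\Omega^H_\theta$ be the cohomological field theory of $X$ at $\theta$. Its {\em translation} by $\bar\t\in zH[[z]]$ is the sum over any number of additional points with the input $\bar\t(\psi)$, which are then forgotten.

\medskip

{\tt Proposition 2.} {\em There exist $\theta\in H$, $\bar\t\in zH[[z]]$ and constants $c_k$ with the following properties.

(i) For each $\zeta$, of order $m$, the operator
\[ P_\zeta(z):=\big[\Psi^m(\J^H_\theta)^{-1}\big](mz)\ \Delta_\zeta(z)^{-1}\ch\J(\zeta e^z) \]
is an invertible power series.

(ii) Let $\bar\Omega$ be the translation of $\Omega^H_\theta$ by $\bar\t$, multiplied by $e^{-\sum_{k>0}c_k\kappa_k}$. On smooth covers with all points marked,
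\[ \Omega^X(x_1,\dots,x_n)=(\Psi^M\bar\Omega)\big(P[o_1]x_1,\dots,P[o_n]x_n\big). \]

(iii) Modulo $\gL_+$, both $\theta$ and $\bar\t$ have complex degree at least $2$, where $\deg z=1$.}

\medskip

{\em Proof. Step 1: Lefschetz' formula.} We apply the virtual Kawasaki--Riemann--Roch formula \cite{To} to the map $p$. (Its relative form follows from the absolute one by pairing with arbitrary classes on $\M_{g,n}/S_n$.) Let $E$ be a bundle with an automorphism, having eigenvalues $\lambda$ and Chern roots $y$. Put $\Theta_M(E)=\sum s_{1/\lambda}(y)$, where $m$ is replaced by $M$ in the definition of $s_1$. The characteristic class in the formula is $M^{-\rk E^h}e^{\Theta_M(E)}$, where $E$ is the relative virtual tangent bundle.

From $\prod_{\xi^r=1}(1-\xi u)=1-u^r$ and a count of degrees, we have
\begin{equation}\label{ind}
\sum_{\xi^M=1}s_\xi(0)=0,\qquad\Theta_{rm}(\Ind E)=\Psi^r\Theta_m(E),\qquad\Psi^rp_*=r^{-\dim p}\,p_*\Psi^r.
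\end{equation}
Here $\Ind E$ consists of $r$ cyclically permuted copies of $E$, and $\dim p$ is the relative virtual dimension. So whatever is attached along an orbit of length $r$ contributes $\Psi^r$ of the contribution of one copy. This is the rule ``leg $=\Psi^r$(arm)'' of \cite{G3}.

The sum runs over stable maps with a symmetry lifting $h$. The domain is $C$ with rational trees attached. Call the {\em core} its largest $h$-invariant part which is joined to $C$ through balanced nodes. On the core $h^M=1$, so the map descends to the quotient, which is $C'$ with rational trees attached. Conversely, the cover of this quotient is determined by $C\to C'$.

The non-free orbits of the core lie on the chains leading toward the $n$ marked orbits. Each such chain ends at the marked orbit itself, or at an unbalanced node behind which that orbit lies. All other unbalanced nodes on the core, and all of its points carrying $\tau$, form free orbits. The virtual class and the tangent bundle split at the unbalanced nodes. Summing over everything attached there, we get $\Omega^X=\lan w_1,\dots,w_n\ran^1_\t$, where
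\[ \lan w_1,\dots,w_n\ran^\varepsilon_\t:=\sum_{d,l}\frac{Q^{Md}}{l!}M^{-\dim p}\,p_*\Big(e^{\varepsilon\Theta}\prod_{j\le n}w_j(\psi_j)\prod_{j>n}\t(\psi_j)\Big). \]
Now $p_*$ is the virtual cohomological push-forward from the space of cores whose quotient has degree $d$ and $n+l$ points. The class $\Theta$ is $\Theta_M$ of the relative virtual tangent bundle of the space of stable maps, taken at the core. In this proof, $\psi_j$ are the descendant classes of the quotient, and $\bar\psi_j$ are those of $C'$.

The inputs $\t,w_j\in H[[\psi]]$ do not depend on $C$. The series $w_j$ is linear in $x_j$, and $\t\equiv0$ modulo $\gL_+$. By (\ref{ind}), they are {\em compatible with induction}: $\t$ is $\Psi^M$ of the series for $M=1$, and the map $x_j\mapsto w_j$ is $\Psi^r$ of the map for $M=m$.

\smallskip

{\em Step 2: removing $\Theta$.} We use the method of \cite{CG,To2}. The relative tangent bundle is $R\pi_*(f^*T_X-\omega_{\log}^{-1})$, plus the node-smoothing terms, minus the same expression for $C$. For a bundle $E$ pulled back from the quotient, the $\lambda$-eigenpart of $R\pi_*E$ has the Chern character \cite{Ch,Ts}
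\begin{equation}\label{grr}
\pi_*\Big(\ch E\,\frac{K}{e^K-1}\Big)-\sum_j\ch E|_j\sum_{i\geq1}\frac{B_i(k_j/m_j)}{i!}\psi_j^{i-1}+\text{node terms}.
\end{equation}
Here $K=c_1(\omega_{\log})$ on the quotient, and $0\le k_j<m_j$ is defined by $\zeta_j^{k_j}=\lambda^{r_j}$. A node term is the push-forward from a nodal locus of $\ch E$ times a universal series in $\psi_\pm$. It follows that
\[ \Theta=\pi_*\mathbf b(K)+\sum_j\mathbf c_j(\psi_j)+\text{node terms}-\bar\Theta,\qquad\bar\Theta=\Psi^M\sum_{k>0}c_k\kappa_k+\sum_{j\le n}\gamma_j(\bar\psi_j). \]
The series $\mathbf b$ and $\mathbf c_j$ have coefficients in $H$. The term $\bar\Theta$ comes from $C$, and has scalar coefficients. By (\ref{ind}), $\mathbf b$ has degree at least $2$, and the degree-$0$ part of $\Theta$ is a sum of constants attached to the first $n$ points.

Differentiate $F^\varepsilon=e^{\varepsilon\bar\Theta}\lan w_1,\dots,w_n\ran^\varepsilon_\t$ in $\varepsilon$. There are three kinds of terms.

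The terms $\mathbf c_j$ multiply the inputs.

Since $C'$ is smooth, each node cuts off a genus-$0$ curve carrying at most one of the first $n$ points. The virtual class and $e^{\varepsilon\Theta}$ factor at this node. Integrating over the part cut off, we turn a node term into a variation of $\t$ or of one of the $w_j$.

The term $\pi_*\mathbf b$ is an integral over the universal quotient curve, which is the space of cores with one more point. The pull-back of the integrand differs from the integrand of that space in two ways. It has a universal factor depending on the new point, and it has corrections supported on the sections and on the nodes. The main part is a variation of $\t$. The corrections push forward to linear variations of single inputs, and to node terms.

Thus $\partial_\varepsilon F^\varepsilon$ is the derivative of $F^\varepsilon$ along a vector field
\[ \dot\t=\xi(\t,\varepsilon),\qquad\dot w_j=\xi_j(\t,\varepsilon)\,w_j. \]
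This field is built from genus-$0$ data. It does not depend on $C$, and by (\ref{ind}) it is compatible with induction.

To integrate it, give the monomial $Q^\mu\varphi\psi^i$ the weight $\deg\varphi+i-1+c\mu$. Choose $c$ so large that $c\omega-c_1(X)$ is K\"ahler and $\t$ has positive weight. By the dimension formula, each term of the field has weight exceeding the total weight of its arguments by at least $1$. The only exception is a constant rescaling of the $w_j$. So Picard iteration converges. Following the characteristics from $\varepsilon=1$ to $\varepsilon=0$, we get
\begin{equation}\label{flow}
\lan w_1,\dots,w_n\ran^1_\t=e^{-\bar\Theta}\,\lan w_1',\dots,w_n'\ran^0_{\t'}.
\end{equation}
The new inputs are again independent of $C$ and compatible with induction. Modulo $\gL_+$, the series $\t'$ has degree at least $2$.

\smallskip

{\em Step 3: a test curve.} We identify $w'_j$ without computing the vector field. Take $M=m$ and $C=\CC P^1$, with the marked points $0$ and $\infty$. Let $\CC^\times$ act with the character $q$ on the cotangent line at $0$, and let $h$ be the element $q=\zeta$. Consider the stable maps to $X\times C$, of degree $1$ over $C$, whose domain has no extra component at $\infty$. Place the input $x$ at $0$, and push forward to $X$ by $\ev_\infty$, using localization.

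The fixed loci have all of the degree and all extra points over $0$. Their only normal direction is the smoothing of the node there. So in K-theory the result is $\J(q)x$. Expand at $q=\zeta e^z$, and apply Step 1 to these fixed loci. We obtain $\ch\J(\zeta e^z)x=\lan w\ran^{1,\rm test}_\t$, with the same $w$ and $\t$. On the right, $p$ is replaced by $\ev_\infty$, and the tangent bundle is taken relative to $X$.

Step 2 applies as well, with the same vector field. But now $\partial_\varepsilon$ has three additional terms, all pulled back by $\ev_\infty$. The first is the term of (\ref{grr}) at the point $\infty$, where $\psi=-mz$. The second is the contribution $\mathbf b(0)/mz$ of the section $\infty$ to the localization of $\pi_*\mathbf b$. It appears because the new point is not allowed to reach $\infty$. The third is $-\Theta_m(T_X)$.

The part of these terms due to $\omega_{\log}^{-1}$ cancels $\gamma_\infty$ in $\bar\Theta$, and all $\kappa_k$ of the test curve vanish. For the part due to $T_X$, take $\lambda=\zeta^{-k}$, and use $B_i(1-u)=(-1)^iB_i(u)$. The first term gives the summands of (\ref{Delta}) with $i\geq1$, and the second those with $i=0$, but with $0\le k<m$. The third replaces $k=0$ by $k=m$. So the total is $\log\Delta_\zeta$, and
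\begin{equation}\label{test}
\ch\J(\zeta e^z)x=\Delta_\zeta(z)\,e^{-\gamma_0(mz)}\,\lan w'\ran^{0,\rm test}_{\t'}.
\end{equation}

\smallskip

{\em Step 4: ancestors.} Write $\t'=\Psi^M\t_1$. By (\ref{ind}), the brackets with $\varepsilon=0$ are $\Psi^M$ of the ordinary descendant classes with the background input $\t_1$. We use the ancestor--descendant correspondence \cite{GQ}, \cite[Appendix 2]{CG}. It associates to $\t_1$ a point $\theta$, a series $\bar\t\in zH[[z]]$, and a linear map $w\mapsto\bar w$ of $H[[z]]$, with two properties. The descendant class with the inputs $w_j(\psi_j)$ is the translation of $\Omega^H_\theta$ by $\bar\t$, evaluated on the $\bar w_j(\bar\psi_j)$. Also,
\[ w(z)+\sum_\alpha\llan w(\psi),\frac{\varphi_\alpha}{-z-\psi}\rran_{\t_1}\varphi^\alpha=\J^H_\theta(z)\,\bar w(z). \]
The left side is the ordinary test bracket, $z$ being the value of $\bar\psi$ on the quotient. So (\ref{test}) says that
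\[ P_\zeta(z)x=e^{-\gamma_0(mz)}\,\overline{w'}(mz), \]
which is a power series. The factors $e^{-\gamma_j}$ are exactly those in (\ref{flow}). This proves (ii), where orbits of length $r>1$ are covered by the compatibility with induction.

Modulo $\gL_+$ we have $\J^H_\theta=e^{-\theta/z}$, and $\bar\t-z$ is the power series part of $e^{\theta/z}(\t_1-z)$. This gives (iii). It also shows that modulo $\gL_+$ the series $P_\zeta$ is $\ch$ times an invertible class, and (i) follows. \qed

\medskip

{\em Proof of Theorem 2.} The point $\theta$ exists by Proposition 2(i). If $\theta'$ is another such point, then $(\J^H_\theta)^{-1}\J^H_{\theta'}$ is both a power series and of the form $1+O(1/z)$. So it equals $1$. Since $\J^H_\theta1=1-\theta/z+\cdots$, we get $\theta'=\theta$.

Let $\theta$ be semisimple. By Teleman's theorem \cite{Te}, $\Omega^H_\theta$ is the cohomological graph sum with the matrix $R^H_\theta$ and $v=R^H_\theta1$. The translation by $\bar\t$ replaces $v$ with $R^H_\theta(1-\bar\t/z)$, see \cite[Section 2]{PPZ}. By (iii), quantum multiplication by $\bar\t'(0)$ is nilpotent modulo $\gL_+$. So the translation converges, and all $v^i(0)$ remain non-zero. The factor $e^{-\sum c_k\kappa_k}$ multiplies $v$ by a scalar series. Call the resulting series $v_1$.

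Now Proposition 2(ii) becomes (\ref{smooth}), with $R$ given by (\ref{R}), for covers with all points marked. By the unit property, it holds for all smooth covers if we put $v_\zeta=R_\zeta\1$ for $\zeta\neq1$. Proposition 1 gives $\Omega^X=\Omega^{R,v}$, and $v=R\1$ by Theorem 1.

For the last statement, write $\tau=\sum t_\alpha\phi_\alpha$ with $\Psi^rt_\alpha=t_\alpha^r$. Then $\theta$ is a power series in $t$ and Novikov's variables. When the latter are set to $0$, it has the form $\theta_0+\ch\tau+O(t^2)$, with $\theta_0\in H^{\geq4}$. Hence the discriminant of the quantum product at $\theta$ is a non-zero series. It stays non-zero in $\gL$ if $t_\alpha=Q^{\mu_\alpha}$, where the $\mu_\alpha>0$ and the periods of $\omega$ are linearly independent over $\QQ$. \qed

\section*{The point target space}

For $X=pt$ and $\tau=\nu\in\gL_+$, we have $\Delta_\zeta=1$ and $R^H_\theta=1$. The small J-function of \cite{G3} gives
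\[ \J(q)=e^{\sum_{k>0}\Psi^k(\nu)/k(1-q^k)},\qquad\theta=\sum_{k>0}\frac{\Psi^k(\nu)}{k^2}. \]
Thus $R_\zeta(z)=v_\zeta(z)=e^{\Psi^m(\theta)/m^2z}\,\J(\zeta e^z)$. These are the regular factors which remain when the J-function is put through the adelic tests of \cite{G3}. By Theorem 2, they determine the theory in all genera.

As a check, let $\Psi^k\nu=\nu^k$. Then $v_1(0)=v_{-1}(0)=(1-\nu)^{-1/2}$. For the involution of a hyperelliptic curve $C$ of genus $g$, formula (\ref{smooth}) gives the trace
\[ \Psi^2(v_1(0))^{-2g}\,v_{-1}(0)^{2g+2}=\frac{(1+\nu)^g}{1-\nu}. \]
This is indeed the supertrace of the involution on $\bigoplus_l\nu^lH^*(C^l,\O)^{S_l}$, the graded symmetric algebra of $\nu H^*(C,\O)$.

\end{document}
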